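\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{main theorem}{Main Theorem}
\newtheorem*{main lemma}{Main Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}

\title[Fano type and Calabi--Yau covers]{Rationally connected varieties
with no Fano type or Calabi--Yau covers of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
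For all $n\geq 3$ and $D\geq 1$ we construct a smooth complex projective
rationally connected $n$-fold $X$ with the following property. If a normal
projective variety $Y$ with $-K_Y$ pseudo-effective has a dominant rational
map of degree $\leq D$ to $X$, then $Y$ is birational to a conic bundle over
a variety of general type (see Main Theorem). For $n=3$, a very general
hypersurface of bidegree $(e,2)$ in $\PP^2\times\PP^2$ with $e\geq 32000D^5$
has this property. It follows that no Fano type variety and no log canonical
Calabi--Yau pair covers $X$ with degree $\leq D$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Rational connectedness (\cite{kmm92}, \cite{ca92}) holds for all FT (Fano
type) varieties (\cite{zh06}, \cite{hm07}). Chen and Shokurov (\cite{cs09})
used finite covers to show that the smooth locus of a complete toric variety
is strongly rationally connected, and they expected the same for FT varieties.
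For klt Fano varieties this is now a theorem. The smooth locus is rationally
connected by Z. Xu (\cite{xu26}, see also \cite{ct26}), and strongly so by
J. Xu and Z. Xu (\cite{xx26}).

This leaves the converse question: how many of the rationally connected
varieties can be reached from toric or FT varieties? Birational maps do not
reach all of them. Building on the rigidity method (\cite{sa81}), Krylov
(\cite{kr18}) found rationally connected varieties not birational to FT
varieties. Koll\'ar (\cite{ko17}) proved that a general hypersurface of
bidegree $(e,2)$ in $\PP^2\times\PP^2$, $e\geq7$, has no birational model with
pseudo-effective anticanonical class.

Much less is known about dominant maps of higher degree, where the question
contains the unirationality problem. Koll\'ar (\cite{ko95}) obtained
divisibility conditions on the degree of a parametrization of a Fano
hypersurface, by primes bounded in terms of the dimension. Pukhlikov
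(\cite{pu20}) excluded rationally connected double covers of certain Fano
varieties. Diller, Ji and Riedl (\cite{djr26}) proved that a standard conic
bundle over $\PP^2$ with very general discriminant of degree $\geq18$ has no
rational multisection of degree two. From degree three on, a cover need not be
Galois, so the equivariant minimal model program does not apply, and its
branch divisor can be arbitrarily large and singular.

We work over $\CC$. A \emph{cover} of $X$ is a variety with a dominant,
generically finite rational map to $X$.

\begin{main theorem}
Let $n\geq3$ and $D\geq1$. There is a smooth projective rationally connected
$n$-fold $X$ such that every normal projective cover $Y$ of $X$ of degree
$\leq D$ with $-K_Y$ pseudo-effective is birational to a conic bundle over a
variety of general type.

For $n=3$, one can take for $X$ any hypersurface of bidegree $(e,2)$ in
$\PP^2\times\PP^2$, $e\geq32000D^5$, whose coefficients are algebraically
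independent over $\QQ$.
\end{main theorem}

Nothing is assumed about the singularities of $Y$ or the monodromy of the
cover. The conic bundles in the conclusion do occur (see Example
\ref{E:sharp}).

\begin{corollary}\label{C:CY}
Let $(Y,\Gamma)$ be a projective log canonical pair with $-(K_Y+\Gamma)$ nef.
Then $Y$ is not a cover of $X$ of degree $\leq D$. This applies to FT
varieties, such as $\PP^n$, and to abelian and Calabi--Yau varieties.
\end{corollary}

Our $X$ is birationally a conic bundle over a variety $B$, and the proof
determines its rationally connected covers of small degree.

\begin{corollary}\label{C:rigid}
A rationally connected cover of $X$ of degree $\leq D$ is birational to the
pullback of $X$ to a cover $V$ of $B$. Every Mori fibre space structure on it
is birational to the projection to $V$.
\end{corollary}

The variety $X$ depends on $D$. We do not exclude covers of all degrees at
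once, and in particular we do not decide whether $X$ is unirational.

The main tool is Theorem \ref{T:irred}, an irreducibility theorem for fibres
of a cover in which the bound does not depend on the genus. Its proof applies
the Hodge index theorem to a fibre square, an idea used by Kulikov
(\cite{ku99}) for generic covers of the plane. Theorem \ref{T:conic} extends
the inequality behind Sarkisov's theorem (\cite{sa81}) to covers. The last
step in the proof of Main Theorem follows \cite{ko17}.

\section{Preliminaries}

We use the minimal model program (MMP) as in \cite{km98} and \cite{bchm}.
Mori fibre spaces are $\QQ$-factorial, and terminal unless a boundary is
given. A Weil divisor $G$ on a normal projective variety is
\emph{pseudo-effective} if $G+A$ is $\QQ$-linearly equivalent to an effective
divisor for every ample $\QQ$-divisor $A$. We omit pullbacks in intersection
numbers with curves.

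Let $Q$ be a smooth conic over the function field of a variety $B$, and let
$\alpha\in\Br\CC(B)$ be its class. For a normal cover $V$ of $B$, the
\emph{discriminant} $\Delta_V$ is the sum of the prime divisors of $V$ at
which $\alpha$ has nonzero residue. Suppose that $Q$ is
\begin{equation}\label{eq:conic}
y^2-vz^2=uw^2,\qquad \ord_\Gamma u=1,\quad \ord_\Gamma v=0 .
\end{equation}
Then $\Gamma\subseteq\Delta_V$ if and only if $v$ is not a square in
$\CC(\Gamma)$. Conversely, $Q$ has such an equation at each component
$\Gamma$ of $\Delta_V$. By Witt's theorem, a conic over a field $F$ is
determined by its class, and this class generates the kernel of the map from
$\Br F$ to the Brauer group of its function field. See \cite{gs06} for these
facts.

\begin{definition}
The conic $Q$ is \emph{$D$-big} if $12DK_V+\Delta_V$ is big for every smooth
projective cover $V$ of $B$ of degree $\leq D$.
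\end{definition}

Birational pushforward preserves $K_V$, $\Delta_V$ and bigness. So in checking
this condition we may blow up $V$.

The next notion is a version, in any genus, of the geometrically free curves
of \cite{cs09}.

\begin{definition}
A \emph{geometrically free curve} on a smooth projective variety $Y$ is a
sufficiently general member of an irreducible family of smooth irreducible
projective curves such that

1) a general member avoids any given closed subset of codimension $\geq2$;

2) a general member is not contained in, and is transversal to, any given
reduced divisor.
\end{definition}

\begin{example}\label{E:free}
Let $Y\dashrightarrow Y'$ be a birational map to a normal projective variety
whose inverse contracts no divisor. Let $Y'\to Z$ be a contraction with
$\dim Z<\dim Y'$. A general complete intersection curve of very ample divisors
in a general fibre lies in the open set where $Y'\cong Y$. It is geometrically
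free on $Y$.
\end{example}

\begin{lemma}\label{L:big}
Let $(Y,\Gamma)$ be a klt pair with $Y$ smooth and projective, and let
$L=K_Y+\Gamma$. Suppose that there is an ample $\QQ$-divisor $A$ such that
$L\cdot C\geq A\cdot C$ for all geometrically free curves $C$. Then $L$ is big.
\end{lemma}

\begin{proof}
If $L$ is not pseudo-effective, the MMP ends with a Mori fibre space
(\cite{bchm}), and Example \ref{E:free} gives $L\cdot C<0$. So $L$ is
pseudo-effective. For rational $t>0$, let $Y'$ be the log canonical model of
$L+tA$ (\cite{bchm}), and let $H$ be the pushforward of $L+tA$, which is
ample. Put $n=\dim Y$. The hypothesis for complete intersection curves on
$Y'$ and the Khovanskii--Teissier inequality give, on a common resolution,
$$H^n\geq A\cdot H^{n-1}\geq (A^n)^{1/n}(H^n)^{(n-1)/n}.$$
Thus $\vol(L+tA)=H^n\geq A^n$. Now let $t\to0$.
\end{proof}

Let $\rho:Y\to V$ be a surjective morphism of smooth projective varieties. We
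write $R_\rho$ for the divisorial part of the zero scheme of
$\rho^*\omega_V\to\Omega_Y^{\dim V}$. If $\rho$ is generically finite, this is
the ramification divisor.

\begin{lemma}\label{L:mult}
Let $\Delta$ be a simple normal crossing divisor on $V$. Let $\Theta$ be the
sum of the prime divisors which have multiplicity one in $\rho^*\Delta$ and
map onto a component of $\Delta$. Then $\rho^*\Delta\leq\Theta+2R_\rho$.
\end{lemma}

\begin{proof}
Logarithmic forms pull back to logarithmic forms. So a prime divisor of
multiplicity $a$ in $\rho^*\Delta$ has multiplicity $\geq a-1$ in $R_\rho$,
which suffices for $a\geq2$. If the image of a prime divisor has codimension
$\geq2$, then $d\rho$ is not surjective along it, so it occurs in $R_\rho$.
\end{proof}

We use three facts about a smooth projective surface mapping onto a curve.
The first two hold componentwise if the surface or its fibres are
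disconnected.

(F1) A divisor of degree zero on each component of a general fibre has square
$\leq0$. This is the Hodge index theorem.

(F2) If $\sum m_i\Xi_i$ is a fibre and $G=\sum a_i\Xi_i$, then
$$-G^2=\sum_{i<j}m_im_j(\Xi_i\cdot\Xi_j)(a_i/m_i-a_j/m_j)^2 .$$
Hence the positive part $G^+$ of any vertical divisor $G$ has
$-(G^+)^2\leq-G^2$.

(F3) The relative canonical divisor of a relatively minimal fibration of genus
$\geq2$ is nef (Arakelov, see \cite{be82}).

\begin{theorem}\label{T:irred}
Let $\tau:S\to T$ be a morphism with connected fibres from a smooth projective
surface onto a smooth curve, with fibre class $\Phi$. Let $f:S\to E$ be a
morphism to an elliptic curve, of degree $d\geq1$ on the fibres. Call $b\in T$
\emph{good} if exactly one component of the fibre $S_b$ dominates $E$ and this
component has multiplicity one. If $k$ points are not good, then
$$K_{S/T}-\frac{k}{64d^4}\,\Phi$$
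is pseudo-effective.
\end{theorem}

\begin{proof}
Curves dominating $E$ are not rational, so they appear on every smooth
projective model. Thus the components of $S_b$ dominating $E$ correspond to
the extensions to $\CC(S)$ of the valuation of $E\times\{b\}\subset E\times T$.
In particular, goodness depends only on $\CC(S)$. Let $R\sim K_{S/T}$ be the
ramification divisor of $(f,\tau):S\to E\times T$, and let $g\geq1$ be the
genus of a general fibre.

\smallskip

\underline{Step 1.} Suppose that $g=1$. We claim that $b$ is good as soon as
$S_b$ has a dominating component of multiplicity one. Let $U$ be a small disc
around $b$. By Hurwitz's formula, the normalization of $E\times T$ in $\CC(S)$
is \'etale over $E\times(U\setminus\{b\})$. This cover is connected, and it is
Galois because the fundamental group is abelian. It is unramified along one
component over $E\times\{b\}$, hence along all. So it is \'etale over
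$E\times U$, and its fibre over $b$ is smooth and connected. This proves the
claim. By Lemma \ref{L:mult}, the sum of the fibres which are not good is
$\leq2R$, and the theorem follows for $g=1$.

\smallskip

\underline{Step 2.} Let $g\geq2$, so $d\geq2$. We may assume that $S$ is
relatively minimal. Put $\omega=K_{S/T}$, $w=2g-2$ and $\Lambda=\omega^2/w$.
The class $\omega-\frac12\Lambda\Phi$ has square zero and positive degree on
$\Phi$, so it is pseudo-effective. It therefore suffices to prove
\begin{equation}\label{eq:count}
k\leq32d^4\Lambda .
\end{equation}
We do so by induction on $d$.

A fibre has at most $d$ dominating components, and $\omega$ is nef. By Lemma
\ref{L:mult}, after discarding at most $2\omega^2/(w/2)=4\Lambda$ points $b$,
each fibre $S_b$ has a dominating component $\Gamma_b$ of multiplicity one
with
\begin{equation}\label{eq:wb}
w_b:=\omega\cdot\Gamma_b\geq w/(2d).
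\end{equation}
Since $p_a(\Gamma_b)\geq1$, adjunction gives $-\Gamma_b^2\leq w_b$.

\smallskip

\underline{Step 3.} Consider the irreducible components $W$ of
$S\times_{E\times T}S$ which dominate $E\times T$, other than the diagonal.
Both projections $W\to S$ have the same degree $m(W)$. Let $r(W)$ be the
degree of the pullback of the diagonal to the normalization of a general fibre
of $W\to T$. At a point where $f$ has ramification index $e$ on a fibre, the
fibre square has $e-1$ off-diagonal branches, each transversal to the
diagonal. Hence $\sum r(W)=w$, while $\sum m(W)=d-1$. We fix $W$ such that,
with $m=m(W)$,
$$\theta:=\frac{r(W)}{mw}\in[1/d,1].$$

Let $\Omega$ be the set of embeddings of $\CC(S)$ in an algebraic closure of
$\CC(E\times T)$. Then $W$ is a Galois orbit in $\Omega\times\Omega$, which we
view as a directed graph. At each vertex $m$ arrows enter and $m$ arrows
leave. So a subset from which no arrow leaves is a union of connected
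components. The connected components are permuted by the Galois group, and are
the embeddings of an intermediate field of degree $d_1\leq d/2$. Let
$S_1\to T$ be its relatively minimal model, with genus $g_1$ and invariants
$\omega_1,w_1,\Lambda_1$.

We discard the points which are not good for $S_1$. If $g_1=1$, no further
point is lost, by Step 1. If $g_1\geq2$, we compute on a resolution of
$S\dashrightarrow S_1$. The ramification formula and (F3) give
$\omega^2\geq\omega\cdot\omega_1$. By (F1) for
$\omega/w-d_1\omega_1/(dw_1)$, we have
$\omega\cdot\omega_1\geq w\Lambda_1/2$. So $\Lambda_1\leq2\Lambda$, and by
induction we lose at most $32(d/2)^4\cdot2\Lambda=4d^4\Lambda$ points.

For a remaining point $b$, extend the valuation of $E\times\{b\}$ to the
algebraic closure. The embeddings which induce $\ord_{\Gamma_b}$ form an orbit
$\Omega_b$ of the decomposition group. This group is transitive on the
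connected components of the graph, since $b$ is good for $S_1$. So if no arrow
leaves $\Omega_b$, then $\Omega_b=\Omega$ and $b$ is good. Let $I$ be the set
of remaining points for which an arrow leaves $\Omega_b$. For $b\in I$ there
is a valuation $\xi_b$ of $\CC(W)$ which lies over $\Gamma_b$ under the first
projection, and over a different dominating component under the second. As
$4+4d^4+24d^4\leq32d^4$, it remains to show that $|I|\leq24d^4\Lambda$.

\smallskip

\underline{Step 4.} Choose a base change $\tilde T\to T$, of degree $\ell$,
whose relatively minimal model $\tilde S\to\tilde T$ is semistable, and put
$\tilde\omega=K_{\tilde S/\tilde T}$. Resolve $\tilde S\dashrightarrow S$ by
$\mu:S^\sharp\to\tilde S$ and $\nu:S^\sharp\to S$. The vertical divisor
$\nu^*\omega-\mu^*\tilde\omega$ is effective by the negativity lemma. Indeed,
it is anti-nef over the normalization of $S\times_T\tilde T$, and its
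pushforward there is at least the conductor. For a divisor $G$ on $S$ put
$G'=\mu_*\nu^*G$. Then $G'^2\geq\ell G^2$, the divisor $\omega'$ is nef,
$\mu^*\omega'\geq\nu^*\omega$, and
\begin{equation}\label{eq:base}
\tilde\omega^2\leq\tilde\omega\cdot\omega'\leq\ell\omega^2 .
\end{equation}

Let $\mathcal K\to\tilde S\times_{\tilde T}\tilde S$ be Knudsen's modification
(\cite{kn83}). It changes only the points $(p,p)$ with $p$ a node. There the
fibre square is $u_1v_1=u_2v_2$, and $\mathcal K$ is the graph of
$\lambda=u_2/u_1=v_1/v_2$. The strict transform $\mathcal D$ of the diagonal
is $\{\lambda=1\}$. It is a Cartier divisor isomorphic to $\tilde S$, with
normal bundle $-\tilde\omega$.

Let $\tilde W$ be a resolution of $W\times_T\tilde T$, possibly disconnected,
which maps to $\mathcal K$. Let $p_1,p_2:\tilde W\to\tilde S$ be the
projections, both of degree $m$, and let $F$ be the pullback of $\mathcal D$.
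Since $F$ maps into $\mathcal D$,
$$F^2=-\tilde\omega\cdot p_{1*}F .$$

We claim that $p_{1*}F\leq\tilde R$, where $\tilde R\sim\tilde\omega$ is the
ramification divisor of $\tilde S\to E\times\tilde T$. On a general fibre this
was seen in Step 3. At a general point $p$ of a component of any fibre, take
coordinates $(u,s)$ with $s$ coming from $\tilde T$. In a local coordinate on
$E$ we have $\partial f/\partial u=s^a\cdot\text{unit}$. So in a fixed small
neighbourhood of $p$, the map $f$ is injective on each fibre $s\neq0$. Hence
$(p,p)$ is not in the image of $\tilde W$. Thus $p_{1*}F$ has no vertical
component, and the claim follows.

Put $N=F-\theta p_1^*\omega'$. The components of the geometric generic fibre
of $W\to T$ are conjugate, so $N$ has degree zero on each of them. By the
claim, nefness and \eqref{eq:base},
\begin{equation}\label{eq:N}
-N^2\leq\tilde\omega\cdot p_{1*}F+2\theta\,\omega'\cdot p_{1*}F
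\leq3\ell\omega^2 .
\end{equation}

\smallskip

\underline{Step 5.} For $b\in I$, let $\gamma_b$ be the positive part of the
vertical divisor $p_1^*\Gamma_b'-p_2^*\Gamma_b'$. We check three properties.

1) $F\cdot\gamma_b=0$. At a node, $\Gamma_b'$ has an equation $u^iv^j$, and
the ratio of its two pullbacks to $\mathcal K$ is a power of $\lambda$. At a
smooth point of a fibre, it has an equation coming from $\tilde T$, and the
ratio is $1$. So $\gamma_b$ is disjoint from $F$.

2) $-\gamma_b^2\leq4m\ell w_b$. Indeed,
$-(p_i^*\Gamma'_b)^2\leq-m\ell\Gamma_b^2\leq m\ell w_b$. Now use (F2) and the
triangle inequality.

3) $p_1^*\omega'\cdot\gamma_b\geq\ell w_b$. Let $t$ be a local parameter at
$b$. The extensions of $\xi_b$ are curves $\Xi$ on $\tilde W$ dominating $E$.
Each has coefficient $\ord_\Xi t$ in $p_1^*\Gamma_b'$ and coefficient zero in
$p_2^*\Gamma_b'$. Also $\sum_\Xi\ord_\Xi(t)\deg(\Xi/\Gamma_b)\geq\ell$,
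because $\tilde W$ has degree $\ell$ over $W$. Since $\omega'$ is nef and
$\mu^*\omega'-\nu^*\omega$ is effective and $\mu$-exceptional, 3) follows.

The $\gamma_b$ lie over distinct points of $T$. So (F1) and \eqref{eq:N} give
$$0\geq\Big(N-\frac{\theta}{4m}\sum_{b\in I}\gamma_b\Big)^2
\geq-3\ell\omega^2+\frac{\theta^2\ell}{4m}\sum_{b\in I}w_b .$$
By \eqref{eq:wb}, $\theta\geq1/d$ and $m\leq d$, we get
$|I|\leq24d^4\Lambda$. This proves \eqref{eq:count}.
\end{proof}

We next bound the discriminant of a conic which is dominated by a family of
curves.

\begin{theorem}\label{T:conic}
Let $\rho:Y\to V$ be a surjective morphism of smooth projective varieties
whose general fibre is a connected curve of genus $g$. Suppose that the
generic fibre has a morphism $\varphi$ of degree $d\geq1$ to a conic $Q$ over
$\CC(V)$ whose discriminant $\Delta$ has simple normal crossings. Let $C$ be a
geometrically free curve on $Y$ not contracted by $\rho$.

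1) If $M$ is a nef $\QQ$-divisor on $Y$ of degree $\mu>0$ on a general fibre,
then
$$\Delta\cdot C\leq4d\,(K_{Y/V}\cdot C+2M\cdot C/\mu).$$

2) If $g\geq1$, then $\Delta\cdot C\leq12d\,K_{Y/V}\cdot C$.
\end{theorem}

\begin{proof}
\underline{Step 1.} For each component $\Gamma$ of $\Delta$, choose a small
neighbourhood $U$ of its generic point, over which $Q$ has a model $X_U$ as in
\eqref{eq:conic}. Blowing up $Y$ does not affect $C$, so we may assume that
$\varphi$ is a morphism $Y_U\to X_U$. If $g\geq1$, we spread out the minimal
regular model over $\mathcal O_{V,\Gamma}$ to a smooth variety $Y_U^{\min}$
with a morphism $Y_U\to Y_U^{\min}$. We shrink $U$ so that $Y_U$ and
$Y_U^{\min}$ are flat over $U$, and the canonical class of $Y_U^{\min}$ is nef
on all fibres. By generic smoothness on strata, we may also assume that at
each point over $\Gamma$ the image of the tangent space of $Y_U$, or of
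$Y_U^{\min}$, contains the tangent space of $\Gamma$.

Let $\Theta$ be as in Lemma \ref{L:mult}, and let $k=\Theta\cdot C$. Then
\begin{equation}\label{eq:k}
\Delta\cdot C\leq k+2R_\rho\cdot C .
\end{equation}
At each of the $k$ points $s\in C\cap\Theta$, the map $C\to V$ meets some
$\Gamma$ transversally inside $U$. So the pullbacks of $Y_U$, $Y_U^{\min}$ and
$X_U$ to $C$ are smooth surfaces near the fibre over $s$.

\smallskip

\underline{Step 2.} Let $\Sigma\to C$ be the minimal resolution of the
normalization of the component of $Y\times_VC$ which dominates $C$. The
inclusion $C\subset Y$ gives a section $P$. The kernel $\mathcal F$ of $d\rho$
is a line bundle of class $R_\rho-K_{Y/V}$. It is a subbundle of $T_Y$ outside
codimension two, hence along $C$. If $\eta$ is a local generator of
$\mathcal F$, then $(s,a)\mapsto(\exp(a\eta)s,s)$ parametrizes a smooth
analytic branch of $Y\times_VC$ containing $P$. So the normalization is smooth
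along $P$, and $P$ has normal bundle $\mathcal F|_C$. Therefore
\begin{equation}\label{eq:P}
h:=-P^2=K_{Y/V}\cdot C-R_\rho\cdot C .
\end{equation}

\smallskip

\underline{Step 3.} For $s\in C\cap\Theta$, the fibre over $s$ of the pullback
of $X_U$ consists of two $(-1)$-curves $l^+,l^-$. The section $\varphi(P)$
meets just one of them, say $l^+$. The vertical divisor
$\delta_s=\varphi^*(l^+-l^-)$ on $\Sigma$ has $\delta_s^2=-4d$ and
$P\cdot\delta_s=1$.

We claim that every line bundle on $Y_U$ has degree zero on $\delta_s$. Pass
to the \'etale double cover $U(\sqrt v)$. The preimage $\tilde\Gamma$ of
$\Gamma$ is irreducible, and over it the conic bundle splits into two divisors
$L^+,L^-$. Write $\varphi^*(L^+-L^-)=\sum a_i\Theta_i$. By flatness, each
$\Theta_i$ dominates $\tilde\Gamma$. Up to sign, $\delta_s$ is the fibre of
this cycle over a general point of $\tilde\Gamma$, and the degree of a line
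bundle on such a fibre does not depend on the point. The deck transformation
preserves the line bundle and changes the sign of the cycle. So the degree is
zero.

Now let $M$ be any nef $\QQ$-divisor on $\Sigma$ of fibre degree $\mu>0$ with
$M\cdot\delta_s=0$ for all $s$. By (F1),
\begin{equation}\label{eq:hodge}
0\geq\Big(P-\frac M\mu+\frac1{4d}\sum_s\delta_s\Big)^2
\geq-h-\frac{2M\cdot P}{\mu}+\frac k{4d}.
\end{equation}
Together with \eqref{eq:k} and \eqref{eq:P}, this proves 1).

\smallskip

\underline{Step 4.} Let $g\geq1$. Near each $s$, the relatively minimal model
$\Sigma^{\min}$ of $\Sigma$ is the pullback of $Y_U^{\min}$, by Step 1. Let
$\omega$ be the pullback to $\Sigma$ of $K_{\Sigma^{\min}/C}$. Then
$\omega\cdot\delta_s=0$ by Step 3, and
$\omega\cdot P\leq K_{\Sigma/C}\cdot P=h$.

If $g\geq2$, then \eqref{eq:hodge} with $M=\omega$ gives $k\leq8dh$.

Let $g=1$. If $Y_U^{\min}$ were smooth over the generic point of $\Gamma$,
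then $v$ would remain a nonsquare on the divisor over $\Gamma$, and the class
of $Q$ would be nonzero on $Y$. This is impossible, as $Y$ maps to $Q$. So
$\Sigma^{\min}$ has at least $k$ singular fibres, and its Euler number is
$\geq k$. By the formulas of Kodaira and Noether, this Euler number is
$12\,\omega\cdot P$. Thus $k\leq12h$.

In both cases $k\leq12dh$, and 2) follows from \eqref{eq:k} and \eqref{eq:P}.
\end{proof}

\begin{example}\label{E:sharp}
Any conic bundle $X$ acquires a section over a cover $V$ of degree $\leq2$ of
its base. So $Y=\PP_V(\mathcal O\oplus\mathcal O(H))$ is a cover of $X$ of
degree $\leq2$. For $H$ sufficiently ample, $-K_Y$ is effective (see
\cite{ko17}). Thus the exception in Main Theorem cannot be removed when
$D\geq2$.
\end{example}

\section{Proof of Main Theorem}

Main Theorem will be deduced from the existence of $D$-big conics.

\begin{main lemma}
Let $D\geq1$.

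1) For $e\geq1000D^5$, a form of bidegree $(e,2)$ on $\PP^2\times\PP^2$ with
coefficients algebraically independent over $\QQ$ defines a $D$-big conic over
$\CC(\PP^2)$.

2) For every $m\geq2$ there are a rationally connected variety $B$ of
dimension $m$ and a $D$-big conic over $\CC(B)$.
\end{main lemma}

We begin with two lemmas. For a morphism $x$ to $\PP^1$, we write $F_x$ for
the class of a fibre.

\begin{lemma}\label{L:survive}
Let $S$ be a smooth projective surface, and let $(x,t):S\to\PP^1\times\PP^1$
be a generically finite morphism of degree $\leq D$. Suppose that a nonzero
nef class $C$ satisfies $K_S\cdot C\leq0$ and $F_x\cdot C\leq F_t\cdot C$.
Then there is a $D$-th root of unity $\zeta$ such that, for all but at most
$256D^4$ values $b\in\CC$, the function $x^3-\zeta$ is a nonsquare on every
component of $t^{-1}(b)$ on which $x$ is nonconstant.
\end{lemma}

\begin{proof}
Let $S\to T\to\PP^1$ be the Stein factorization of $t$. Let $c$ be the degree
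of $T\to\PP^1$, let $\Phi\equiv F_t/c$ be the fibre class of $S\to T$, and put
$d=F_x\cdot\Phi$. Then $cd\leq D$.

The square roots of the $D$ polynomials $x^3-\zeta$ generate an extension of
$\overline{\CC(T)}(x)$ of degree $2^D>d$. So for some $\zeta$, the function
$x^3-\zeta$ is a nonsquare on the geometric generic fibre of $S\to T$. Let
$S'\to S$ be a smooth model of $\CC(S)(\sqrt{x^3-\zeta})$. Then $S'\to T$ has
connected fibres, and they map with degree $d$ to the elliptic curve
$y^2=x^3-\zeta$. If $x^3-\zeta$ is a square on a fibre component on which $x$
is nonconstant, then this component splits in $S'$, and its image in $T$ is
not good.

Let $k$ be the number of points which are not good, and put $a=k/(64d^4)$. By
Theorem \ref{T:irred}, $K_{S'/T}-a\Phi$ is pseudo-effective. The branch
divisor of $S'\to S$ is contained in four fibres of $x$, and $\deg K_T\geq-2$.
Pushing forward to $S$, we find that $K_S+2F_x+(2-a)\Phi$ is pseudo-effective.
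Since $F_x+F_t$ is big, $F_t\cdot C>0$. Intersecting with $C$ gives
$a\leq2+2c\leq4c$. Hence $k\leq256cd^4\leq256D^4$.
\end{proof}

\begin{lemma}\label{L:special}
Let $q_0,q_1$ be ternary quadratic forms over $\CC(\PP^2)$, and suppose that
$q_0$ defines a $D$-big conic. Then $q_0+sq_1$ defines a $D$-big conic over
the function field of the plane over $\overline{\CC(s)}$.
\end{lemma}

\begin{proof}
Put $\varepsilon=1/(12D)$, and let $\alpha,\alpha_0$ be the classes of the
conics $q_0+sq_1$ and $q_0$. Suppose that $K_V+\varepsilon\Delta_V$ is not big
for a smooth projective cover $V$ of degree $\leq D$ over $\overline{\CC(s)}$.
We may assume that $\Delta_V$ has simple normal crossings.

We spread $V$ out to a smooth threefold $\mathcal V$, projective over a smooth
curve $T$, with a morphism to $\PP^2\times T$. Here $T$ covers the $s$-line
and has a point $o$ over $s=0$. By enlarging $\CC(T)$, we arrange that the
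horizontal part of the discriminant of $\alpha$ is the closure $\mathcal H$ of
$\Delta_V$. After blowing up and shrinking $T$, the discriminant is contained
in $\mathcal H+(\mathcal V_o)_{\rm red}$, and this divisor has simple normal
crossings. Let $V_0$ be a component of $\mathcal V_o$ which dominates
$\PP^2\times\{o\}$. It has degree $\leq D$ over the plane. The class $\alpha$
is unramified along $V_0$ and restricts to $\alpha_0$ there.

Run the MMP over $T$ for the dlt pair with boundary
$\Xi=\varepsilon\mathcal H+(\mathcal V_o)_{\rm red}$, and stop early if the
next step contracts $V_0$. Let $\mathcal V',\Xi',V_0'$ be the result. Then
$V_0'$ is normal, and
$$(K_{\mathcal V'}+\Xi')|_{V_0'}=K_{V_0'}+\Diff$$
is not big. Indeed, if $V_0'$ is about to be contracted, or $\mathcal V'$ is a
Mori fibre space, then $V_0'$ is covered by curves on which this divisor is
negative. Otherwise $K_{\mathcal V'}+\Xi'$ is nef over $T$. It has square zero
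on a general fibre, hence on every component of the special fibre.

By the formula for the different (\cite{ko13}, Sections 3.3 and 4.1), its
nonzero coefficients are $\geq\varepsilon$. Moreover, if a curve
$\Gamma\subset V_0'$ has coefficient zero, then $\mathcal V'$ is smooth at the
generic point of $\Gamma$, and no other component of $\Xi'$ contains $\Gamma$.
In that case $\alpha$ is unramified along all divisors containing $\Gamma$. By
purity for regular rings of dimension two (\cite{ag60}), $\alpha$ lies in
$\Br\mathcal O_{\mathcal V',\Gamma}$, so $\alpha_0$ is unramified at $\Gamma$.
Thus $\Diff\geq\varepsilon\Delta_{V_0'}$. Since $q_0$ is $D$-big,
$K_{V_0'}+\Diff$ is big, a contradiction.
\end{proof}

We fix some notation for the rest of the paper. Let $Q$ be a conic over
$\CC(B)$, let $X$ be a model of its function field, and let $Y$ be a cover of
$X$. Let $V$ be a smooth projective model of the algebraic closure of $\CC(B)$
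in $\CC(Y)$, on which $\Delta_V$ has simple normal crossings. A suitable
smooth projective model of $Y$ has a morphism $\rho$ to $V$ whose general
fibre is a connected curve of some genus $g$. The generic fibre maps to the
pullback of $Q$ with some degree $d$, and
$$d\cdot\deg(V/B)=\deg(Y/X).$$

\begin{proof}[Proof of Main Lemma]
\underline{Step 1.} We give an explicit $D$-big conic over $\CC(x,t)$. Put
$N=320D^4$ and $p(s)=s^{DN}-1$. Let $Q_0$ be the conic $y^2-vz^2=uw^2$ with
$$u=p(x)p(t),\qquad v=p(x)^2(x^3-t^N)+p(t)^2(t^3-x^N).$$
Let $V\to\PP^1\times\PP^1$ be a generically finite morphism of degree $\leq D$
from a smooth projective surface, with ramification divisor
$R\sim K_V+2F_x+2F_t$. We must show that $(12DK_V+\Delta_V)\cdot C>0$ for
every nonzero nef class $C$. This is clear if $K_V\cdot C>0$, so let
$K_V\cdot C\leq0$. By symmetry we may assume that
$F_x\cdot C\leq F_t\cdot C=:c$. Then $c>0$, and both $-K_V\cdot C$ and
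$R\cdot C$ are $\leq4c$.

Take $\zeta$ from Lemma \ref{L:survive}. At least $64D^4$ of the $N$ solutions
of $b^N=\zeta$ are not exceptional. For such a $b$, let $\Gamma$ be a
component of $t^*(b)$ of multiplicity one on which $x$ is nonconstant. Then
$\ord_\Gamma u=1$, and $v|_\Gamma=p(x)^2(x^3-\zeta)$ is not a square. So
$\Gamma\subseteq\Delta_V$. By Lemma \ref{L:mult}, $\Delta_V+2R$ contains
$64D^4$ whole fibres of $t$. Hence
$$(12DK_V+\Delta_V)\cdot C\geq(-48D-8+64D^4)\,c>0 .$$

\smallskip

\underline{Step 2.} We prove 1). The polynomials $u,v$ have degree at most
$(2D+1)N\leq e$. So the equation of $Q_0$ can be homogenized to a form $q_0$
of bidegree $(e,2)$ with rational coefficients. Let $q_1$ be the given form.
The coefficients of $q_0+sq_1$ are algebraically independent over $\QQ$, so
some field isomorphism $\CC\cong\overline{\CC(s)}$ takes $q_1$ to $q_0+sq_1$.
Being $D$-big is preserved by isomorphisms of the ground field. Now apply
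Lemma \ref{L:special}.

\smallskip

\underline{Step 3.} We prove 2) by induction on $m$, starting from Step 1. Let
$Q$ be a $D$-big conic over $\CC(B)$, and let $X$ be a smooth projective model
of its function field. It is rationally connected by \cite{ghs03}. Choose a
transcendence basis $x,x_2,\ldots,x_m$ of $\CC(B)$, and extend it by $t$ to a
transcendence basis of $\CC(X)$. Put
$$D_1=D\cdot[\CC(X):\CC(t,x,x_2,\ldots,x_m)],\qquad N=320D_1^4,$$
and let $Q'$ be the conic over $\CC(X)$ given by
$$y^2-(x^3-t^N)z^2=(t^{D_1N}-1)w^2 .$$
We show that $Q'$ is $D$-big.

Let $Y$ be a smooth projective cover of $X$ of degree $\leq D$, with
$\rho:Y\to V$ as above. We may assume that $t,x,x_2,\ldots,x_m$ are morphisms
on $Y$, and that the discriminant $\Delta'$ of $Q'$ on $Y$ has simple normal
crossings. Put $\varepsilon=1/(12D)$ and
$$L=K_Y+\varepsilon\Delta',\qquad G=K_V+\varepsilon\Delta_V .$$
Here $\Delta_V$ is the discriminant of $Q$, so $G$ is big. We claim:

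$(*)$ $L$ has positive degree on a general fibre of $\rho$, and
$L\cdot C\geq G\cdot C$ for every geometrically free curve $C$ on $Y$.

The first assertion implies the second for curves contracted by $\rho$. It
also implies that $L+a\rho^*G$ is big for $a\gg0$. Write this divisor as
$A+(\text{effective})$ with $A$ ample. Then $(*)$ gives
$(1+a)L\cdot C\geq A\cdot C$ for all geometrically free $C$, and $L$ is big by
Lemma \ref{L:big}.

\smallskip

\underline{Step 4.} It remains to prove $(*)$. For $g\geq2$ it follows from
Theorem \ref{T:conic} 2). Let $g\leq1$.

Let $S$ be a connected component of the geometric generic fibre of
$(x_2,\ldots,x_m):Y\to(\PP^1)^{m-1}$. It is a smooth projective surface over a
field isomorphic to $\CC$, and $(x,t)$ has degree $\leq D_1$ on it. The fibres
of $\rho$ give a nonzero nef class on $S$, on which $K_S$ has degree
$2g-2\leq0$ and $F_x$ has degree $0$. So Lemma \ref{L:survive} applies to $S$.
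It gives $\zeta$ and at least $64D_1^4$ nonexceptional solutions of
$b^N=\zeta$.

For such a $b$, let $\Gamma\subset Y$ be a component of $t^*(b)$ of
multiplicity one which dominates $V$. The components of the geometric generic
fibre are conjugate, so $\Gamma$ induces a curve on $S$, and $x$ is
nonconstant on it. Hence $x^3-\zeta$ is not a square on $\Gamma$, and
$\Gamma\subseteq\Delta'$. Let $R\sim K_{Y/V}+2F_t$ be the ramification divisor
of $(\rho,t):Y\to V\times\PP^1$. By Lemma \ref{L:mult}, $\Delta'+2R$ contains
$64D_1^4$ fibres of $t$. So for a general fibre or a geometrically free curve
$C$,
$$L\cdot C\geq K_V\cdot C+(1-2\varepsilon)R\cdot C
+(64\varepsilon D_1^4-2)F_t\cdot C .$$
The last coefficient is positive, so $L$ is positive on a general fibre. If
$C$ is not contracted, Theorem \ref{T:conic} 1) with $M=F_t$ gives
$\varepsilon\Delta_V\cdot C\leq\frac13R\cdot C\leq(1-2\varepsilon)R\cdot C$.
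This proves $(*)$.
\end{proof}

\begin{proof}[Proof of Main Theorem]
By Main Lemma, there is a $2D$-big conic $Q$ over $\CC(B)$, where $B$ is
rationally connected of dimension $n-1$. Let $X$ be a smooth projective model
of its function field. It is rationally connected by \cite{ghs03}. For $n=3$
and $e\geq1000(2D)^5$, we can take the hypersurface in the statement, which is
smooth by Bertini's theorem.

Let $Y_0$ be a normal projective cover of $X$ of degree $\leq D$. Let $Y$ be a
resolution of $Y_0$ with $\rho:Y\to V$ as above, and let $\alpha$ be the class
of $Q$ over $\CC(V)$. The divisor $aK_V+\Delta_V$ is big for $0<a\leq24D$.

\smallskip

\underline{Step 1.} Suppose that $g\geq1$. By Theorem \ref{T:conic} 2),
$$12D\,K_Y\cdot C\geq(12DK_V+\Delta_V)\cdot C>0$$
for every geometrically free curve not contracted by $\rho$. Taking a general
complete intersection curve on $Y_0$, we see that $-K_{Y_0}$ is not
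pseudo-effective. Since also $K_Y$ has degree $2g-2\geq0$ on a general fibre,
Example \ref{E:free} shows that the MMP for $Y$ does not end with a Mori fibre
space. So $Y$ is not uniruled.

Suppose that $g=0$ and $\alpha=0$. Then $\Delta_V=0$, so $K_V$ is big. Thus
$Y_0$ is birational to a conic bundle over a variety of general type.

From now on let $g=0$ and $\alpha\neq0$. The generic fibre of $\rho$ is a
conic whose function field splits $\alpha$. By Witt's theorem it is isomorphic
to the pullback of $Q$. So Theorem \ref{T:conic} applies with $d=1$. We will
show that $-K_{Y_0}$ is not pseudo-effective.

\smallskip

\underline{Step 2.} Let $\pi:Y'\to Z$ be any Mori fibre space birational to
$Y$. We may assume that there is a birational morphism $\sigma:Y\to Y'$. For
$A$ sufficiently ample on $Z$, the divisor $M=\sigma^*(-K_{Y'}+\pi^*A)$ is
nef. As $Y'$ is terminal, its degree $\mu$ on a general fibre of $\rho$ is at
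least that of $-K_Y$. So $\mu\geq2$.

Let $C$ be a general complete intersection curve in a general fibre of $\pi$.
Then $M\cdot C=-K_Y\cdot C>0$. If $\rho$ does not contract $C$, Theorem
\ref{T:conic} 1) gives
$$\Delta_V\cdot C\leq4(K_{Y/V}\cdot C-K_Y\cdot C)=-4K_V\cdot C .$$
This is impossible, because $4K_V+\Delta_V$ is big. So $\rho$ contracts $C$.
Hence the general fibres of $\pi$ and $\rho$ coincide, and $Z$ is birational
to $V$.

\smallskip

\underline{Step 3.} Suppose that $-K_{Y_0}$ is pseudo-effective. Take a
$\QQ$-factorial terminal modification of $Y_0$ with relatively nef canonical
class. Its anticanonical class is pseudo-effective by the negativity lemma.
Running the MMP, we obtain a Mori fibre space $\pi:Y'\to Z$ with $-K_{Y'}$
pseudo-effective. By Step 2, its generic fibre is the conic with class
$\alpha$.

Let $T\subset Z$ be a general complete intersection curve. Since $Y'$ is
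smooth in codimension two, $\Sigma=\pi^{-1}(T)$ is a smooth surface. The
divisor $-K_{\Sigma/T}$ is ample over $T$, so each singular fibre is a pair of
$(-1)$-curves. If $k$ is the number of singular fibres, then
$K_{\Sigma/T}^2=-k$ and $k\geq\Delta_Z\cdot T$.

The relative Picard number of $\pi$ is one. So every divisor class on $Y'$ has
the form $S\equiv-aK_{Y'/Z}+\pi^*A$, and we can define a linear function
$$\lambda(S)=(A+aK_Z)\cdot T-a/6 .$$
We have $\lambda(-K_{Y'})=-1/6$. To get a contradiction, we show that
$\lambda(S)\geq0$ for every prime divisor $S$. We may take $T$ general with
respect to $S$. The fibre degree of $S$ is $2a$, and $a$ is an integer because
$\alpha\neq0$.

If $a=0$, then $\lambda(S)=A\cdot T\geq0$, since $S|_\Sigma$ is effective.

If $a\geq1$, then $S_T=S|_\Sigma$ is a reduced curve, finite over $T$. Let
$r\geq0$ be the degree of the ramification divisor of its normalization over
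$T$. By adjunction,
$$r\leq(K_{\Sigma/T}+S_T)\cdot S_T=(4a-2)\,A\cdot T-a(a-1)k .$$
For $a\geq2$ this gives $A\cdot T\geq ak/6$. As $(6K_Z+\Delta_Z)\cdot T$ is a
positive integer, $\lambda(S)\geq0$.

For $a=1$, the divisor $S$ is a cover of $B$ of degree $\leq2D$ on which $Q$
has a rational point. Since $Q$ is $2D$-big, $S$ is of general type. So
$2K_Z+H$ is big, where $H$ is the branch divisor of the normalization of $Z$
in $\CC(S)$. Also $2A\cdot T\geq r=H\cdot T$. Hence
$\lambda(S)\geq\frac12(2K_Z+H)\cdot T-\frac16>0$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{C:CY} and \ref{C:rigid}]
Let $(Y,\Gamma)$ be projective and log canonical with $-(K_Y+\Gamma)$ nef.
Then $-K_Y$ is pseudo-effective. By a theorem of Zhang (\cite{zh05}), every
smooth projective variety dominated by $Y$ is uniruled or has Kodaira
dimension zero. So $Y$ does not dominate a positive-dimensional variety of
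general type, and Corollary \ref{C:CY} follows from Main Theorem.

A rationally connected cover has $g=0$ and $\alpha\neq0$ by Step 1 above. So
Corollary \ref{C:rigid} follows from Steps 1 and 2.
\end{proof}

\end{document}
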